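\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\spr}{\mathcal B_e}
\newcommand{\fix}{\mathcal B_e^{gr}}
\newcommand{\Nt}{\widetilde{\mathcal N}}
\newcommand{\St}{\widetilde S}
\newcommand{\an}[1]{\langle #1\rangle}
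\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Exceptional collections on the fixed loci of Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $e$ be a nilpotent element of a complex simple Lie algebra, and let $\fix$ be the fixed locus in its Springer fiber of the torus of an $\mathfrak{sl}_2$-triple. We prove, uniformly in all types, that $D^b(\fix)$ has a full exceptional collection permuted by the reductive centralizer of $e$. As a centrally extended set, this collection is Lusztig's canonical basis, the set that describes the asymptotic affine Hecke algebra. In particular, the canonical basis maps equivariantly onto the connected components of $\fix$ and, for even $e$, onto the irreducible components of the Springer fiber. The collection is obtained from the simple exotic sheaves by mutations along a spectral curve of the trigonometric Knizhnik--Zamolodchikov connection.
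\end{abstract}

\section{Introduction}
Let $G$ be a simply connected simple group over $\bC$ with Lie algebra $\fg$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\fg$, and let $Q_e$ be its centralizer. The torus generated by $h$ acts on the Springer fiber $\spr$. Its fixed locus $\fix$ is a smooth projective $Q_e$-variety \cite{DLP}. We write $\Con(\fix)$ for its set of connected components and $\Irr(\spr)$ for the set of irreducible components of $\spr$.

Representation theory attaches another finite $Q_e$-set to $e$. This is the set $Y_e$ that indexes Lusztig's canonical basis of the K-theory of $\spr$ \cite{Lu,BM}. It is \emph{centrally extended}: each stabilizer comes with a central extension by $\bC^\times$. Its orbits are the left cells in the two-sided cell of $e$ in the affine Weyl group, and the corresponding block $J_e^{aff}$ of the asymptotic Hecke algebra is $K_0^{Q_e}(Y_e\times Y_e)$ \cite{BO,BL}. The same ring is also isomorphic to $K_0^{Q_e}(\fix\times\fix)$ \cite{BKK,Pr}. In classical types, Hoang \cite{Ho2} used $\fix$ to classify the stabilizers in $\Irr(\spr)$, and found that they recover the subgroups attached to left cells of the finite Weyl group.

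These results suggest that the variety $\fix$ is built out of the finite set $Y_e$. In \cite{Ho1}, Hoang proposed to make this precise with exceptional collections, and constructed them for classical $\fg$ when $e$ has at most four Jordan blocks. For $e=0$ the variety $\fix$ is the flag variety, where the existence of a full exceptional collection in all types is a theorem of Samokhin and van der Kallen \cite{SvdK}. Our main result covers every nilpotent element in every type.

\begin{thm}[Theorem \ref{main}]
The category $D^b(\fix)$ has a full exceptional collection whose objects are permuted by $Q_e$. The set of these objects is isomorphic to $Y_e$ as a centrally extended $Q_e$-set.
\end{thm}

\subsection{Corollaries}
An exceptional object lives on a single connected component. The number of objects on a component $X$ is the rank of $K_0(X)$, which is $\dim H^*(X)$ by \cite{DLP}. For even $e$ we have $\Con(\fix)\cong\Irr(\spr)$ by \cite[Corollary 3.3]{DLP}. This gives the following relation between cells and components.

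\begin{cor}
There is a $Q_e$-equivariant surjection $Y_e\to\Con(\fix)$ whose fiber over $X$ is a full exceptional collection on $X$ and has $\dim H^*(X)$ elements. For even $e$, it is an equivariant surjection $Y_e\to\Irr(\spr)$.
\end{cor}

In the language of \cite{Ho1}, every $Q_e$-orbit of components has a categorical finite model, and $Y_e$ is the disjoint union of these models. This proves the conjecture on finite models stated in the introduction of \cite{Ho1}, apart from its uniqueness assertion, which we do not consider. Our surjection is constructed from a path, and we do not claim that it is independent of this choice.

\subsection{Contents}
In Section 2 we compare two filtrations of the category of equivariant sheaves supported on $\spr$. The first has semisimple quotients indexed by $Y_e$. The quotients of the second are the derived categories of the parts of $\fix$. We show by the maximum principle that any \emph{harmonic family} of filtrations that ends at the second must pass through the first. This reduces the theorem to the existence of one such family.

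The family is constructed on the whole Springer resolution, where a second torus is available. Section 3 explains how to transport exceptional collections along motions of points on an elliptic curve $\bC/(\bZ+\bZ\tau)$. In Section 4 the motion is given by a spectral curve. Its monodromy can be computed for large $\tau$ and does not change as $\tau$ varies. In Section 5 we let $\tau$ tend to $0$.

Mutation along braids of critical values comes from Dubrovin's conjecture \cite{Du}, and the connection that we use is the quantum connection of the Springer resolution \cite{BMO}. The local picture in Section 4.2 is a spectral network \cite{GMN}. Section 2.3 is suggested by the harmonic maps to buildings of \cite{KNPS} and by the uniqueness of Kazhdan--Lusztig bases. The objects of Section 3.2 are Lusztig's standard basis \cite{Lu}, or stable envelopes \cite{SZZ}.

\section{Two filtrations and the main theorem}
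\subsection{Notation}
All functors are derived, and ``generated'' refers to thick subcategories. Choose a maximal torus $T$ and positive roots so that $h$ is dominant. Let $\fn$ be the sum of the positive root spaces and $L$ the centralizer of $h$. Write $l$ for the length function on the Weyl group $W$, and put $\Inv(w)=\{\alpha>0: w^{-1}\alpha<0\}$. The line bundle $\cO(\mu)$ on the flag variety is ample for regular dominant $\mu$. It has weight $w\mu$ at the fixed point $\fb_w$, so $\fb_{w_0}\supset\fn$.

Let $\Nt$ be the Springer resolution and $\St\subset\Nt$ the preimage of the Slodowy slice $S=e+\fg^f$. The group $\bC^\times$ acts on both by $c\cdot(x,\fb)=(c^{-2}h(c)x,h(c)\fb)$. Unless stated otherwise, weights refer to this action, and $\an{k}$ raises weights by $k$. Let $\cD$ be the bounded derived category of $\bC^\times$-equivariant coherent sheaves on $\St$ supported on $\spr$.

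Let $W_a$ be the semidirect product of $W$ and the root lattice, with translations $\mathsf t_\mu$ and dominant fundamental alcove $A_0$. Its braid group $B_a$ acts on the equivariant derived categories of $\Nt$ and $\St$, compatibly with base change and with $Q_e$ \cite{Ri,BR}. The element $\theta_\mu$ acts by tensoring with $\cO(\mu)$. For each simple reflection $s$ of $W_a$ there are a triangle and an isomorphism
\begin{equation}\label{triangle}
T_sX\an{1}\to X\to R_sX,\qquad T_sR_sX\cong R_sX\an{1}[1].
\end{equation}
For $s=s_\alpha\in W$, let $i$ be the inclusion of the divisor with ideal $\cO(\alpha)\an2$, and let $q$ be its $\mathbb P^1$-fibration over $T^*(G/P_s)$. Then
\begin{equation}\label{R}
R_sX=i_*\big(q^*q_*(i^*X(-\rho))(\rho-\alpha)\big)[1].
\end{equation}
The affine generator is conjugate to a finite one in the extended braid group.

There is a map $b:W_a\to B_a$ with $b(1)=1$ and $b(ys)=b(y)T_s$ whenever $ysA_0$ is on the positive side of the wall separating it from $yA_0$. It satisfies $b(\mathsf t_\mu y)=\theta_\mu b(y)$ \cite{Ra}. If a bar denotes the automorphism $T_s\mapsto T_s^{-1}$, then $\overline{b(y)}=T_{w_0}b(w_0y)$.

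Fix a regular dominant $\lambda$ in the root lattice such that the numbers $h_w=\an{w\lambda,h}$ distinguish the cosets $W_Lw$. Fix a generic $\delta_0\in A_0$, and put $\delta(\zeta)=\delta_0+\zeta\lambda$. Genericity means that this line meets one wall at a time, and that the numbers $\an{w\delta_0,h}$ for different cosets are distinct modulo $\frac12\bZ$.

\subsection{The canonical basis and the windows}
By a \emph{filtration} we mean an increasing, right-continuous family of thick subcategories $\sF_t$, $t\in\bR$, with $\sF_t\an1=\sF_{t+1}$ and finitely many jumps modulo $\bZ$.

Choose an automorphism of $\fg$ in the outer class of the Chevalley involution that sends $(e,h,f)$ to $(-e,h,-f)$. Composed with $x\mapsto-x$, it gives an automorphism $\varpi$ of $\St$ with $\varpi^*\cO(\mu)=\cO(-w_0\mu)$. We recall the following properties of the graded simple exotic sheaves $L_y$, $y\in Y_e$.

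\begin{thm}[{\cite[Sections 5 and 6]{BM}}]\label{BM}\leavevmode
\begin{enumerate}
\item The $L_y\an k$ generate $\cD$, and $Q_e$ permutes the $L_y$. For $k\geqslant0$, the space $\Hom^\bullet(L_y\an k,L_{y'})$ is $\bC$ if $k=0$ and $y=y'$, and is zero otherwise.
\item For some integer $c$, the duality $\bD X=\varpi^*(T_{w_0}^{-1}X)^\vee\an c$ sends each $L_y$ to a shift of some $L_{y'}$ with $y'\in Q_ey$. Moreover $\bD T_s\cong T_s^{-1}\bD$ for all $s$.
\end{enumerate}
\end{thm}
In (2), the permutation $y\mapsto y'$ preserves orbits because Lusztig's involution, which fixes the canonical basis, differs from $\bD$ by a linear combination of elements of $Q_e$ \cite[Section 12]{Lu}. The central extension attached to an exceptional object $E$, and in particular to $L_y$, is the group of pairs $(g,\,gE\cong E)$.

Let $\sK_t$ be generated by the $L_y\an k$ with $k\leqslant t$. Each $\sK_k/\sK_{k-1}$ is \emph{semisimple}, that is, generated by finitely many mutually orthogonal exceptional objects. Comparing top pieces in Theorem \ref{BM} gives
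\begin{equation}\label{positive}
X\in\sK_k\setminus\sK_{k-1}\ \Longrightarrow\ \Hom^\bullet(\bD(gX)\an{2k},X)\neq0\quad\text{for some }g\in Q_e.
\end{equation}

Next, let $Z_w=\spr\cap L\fb_w$, so that $\fix=\bigsqcup_{w\in W_L\backslash W}Z_w$. Let $\kappa_w$ be the sum of the positive weights of the cotangent space of $\St$ at a point of $Z_w$. Put $n_w(\delta)=\an{w\delta,h}+\kappa_w/2$ and
$$\sG^\delta_t=\{X\in\cD:\ X|_{Z_w}\text{ has weights }\leqslant t+n_w(\delta)\text{ for all }w\}.$$
We apply the window theorem to the Bia\l ynicki-Birula strata of $\spr\subset\St$.

\begin{thm}[{\cite[Theorem 2.10, Amplification 2.11]{HL}}]\label{HL}
Let $\delta=\pm\delta_0$. The category $\cD$ has a semiorthogonal decomposition into $\sG_t^\delta$ and its left orthogonal, which consists of the objects with weights $>t+n_w(\delta)-\kappa_w$ on each $Z_w$. The jumps occur when $t+n_w(\delta)\in\bZ$. At a jump, taking the part of weight $t+n_w(\delta)$ on $Z_w$ is an equivalence $\sG^\delta_t/\sG^\delta_{<t}\cong D^b(Z_w)$.
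\end{thm}
Consequently, for $X\in\sG_t^{\delta}$ and $X'\in\sG_{t'}^{-\delta}$,
\begin{equation}\label{pairing}
\Gamma(X\otimes X')\text{ has weights }\leqslant t+t'.
\end{equation}
The part of weight $t+t'$ is the Euler pairing of the top pieces on $Z_w$, up to a sign and a line bundle. This pairing is nondegenerate on $K_0(Z_w)_{\mathbb Q}$ by \cite{DLP}. Both $\sK$ and $\sG^\delta$ are right orthogonals, and it follows that they are \emph{commensurable}: $\sK_{t-C}\subset\sG_t^\delta\subset\sK_{t+C}$ for some $C$.

\subsection{Harmonic families}
Let $\Sigma\subset\bR$ be the set of $\zeta$ such that $\delta(\zeta)$ lies on a wall, and let $\Omega=\bC\setminus\Sigma$. Then $\Omega/\bZ$ is a punctured sphere. A path $\gamma$ in $\Omega$ from $0$ to an integer is homotopic to a sequence of half-turns around points of $\Sigma$. A half-turn leading from an alcove $yA_0$ to $ysA_0$ contributes $T_s$ if it is clockwise and $T_s^{-1}$ otherwise. Let $b(\gamma)$ be the product. We have $b(\bar\gamma)=\overline{b(\gamma)}$.

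A family on the universal cover of $\Omega$ is \emph{equivariant} if each deck transformation $\gamma$ over $\Omega/\bZ$ acts on it by $b(\gamma)$. We lift complex conjugation so that it fixes the base point $0$. The points $\pm iR$ are reached from $0$ by straight paths.

\begin{defin}\label{harmonic}
A \emph{harmonic family} is an equivariant family of filtrations $\sF^\zeta$ of $\cD$, defined away from a finite subset of $\Omega/\bZ$, with the following properties.
\begin{enumerate}
\item Near each point $\zeta_0$ there are subcategories $\cP_i$ and pairwise distinct harmonic functions $t_i$ such that $\sF_t^\zeta$ is generated by the $\cP_i$ with $t_i(\zeta)\leqslant t$. The pairs $(\cP_i,t_i)$ form finitely many orbits under $(\an1,+1)$. The $\cP_i$ with $t_i(\zeta_0)=t$ are semiorthogonal, in some order, modulo $\sF^{\zeta_0}_{<t}$.
\item A finite graph cuts the sphere into simply connected regions. On each region $\sF^\zeta$ has such a description, with the $t_i$ bounded and nowhere equal.
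\item As $R\to\infty$ we have $\sF^{iR}\to\sG^{\delta_0}$ and $\sF^{-iR}\to T_{w_0}\sG^{w_0\delta_0}$. This means eventual equality at each $t$ that is not a jump of the limit.
\end{enumerate}
\end{defin}

\begin{pro}\label{existence}
A harmonic family exists.
\end{pro}
This proposition is proved in Sections 3--5. We first deduce the main theorem from it.

\begin{thm}\label{main}
Each $D^b(Z_w)$ has a full exceptional collection made of $Q_e$-stable blocks of mutually orthogonal objects. The union of these collections is isomorphic to $Y_e$ as a centrally extended $Q_e$-set.
\end{thm}
\begin{proof}
Let $\sF^\zeta$ be a harmonic family. By (1) and (3), every $\sF^\zeta$ is commensurable with $\sK$. We will define three functions on $\Omega/\bZ$ minus a finite set. Each is locally a maximum, or locally a minimum, of finitely many harmonic functions, and is bounded by (2). Such a function is constant by the maximum principle. Its value is then found from (3).

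\textbf{Step 1: Invariance.} For $g\in Q_e$, consider $\inf\{a: g\sF^\zeta_t\subset\sF^\zeta_{t+a}\text{ for all }t\}$. Let $t$ be minimal with $g\cP_i\subset\sF_t^{\zeta_0}$. By semiorthogonality, there is a smallest set $J$ of indices at level $t$ such that $g\cP_i$ lies in the category generated by $\sF_{<t}^{\zeta_0}$ and the $\cP_j$, $j\in J$. So our function is locally a maximum of functions $t_j-t_i$. It tends to $0$ at $i\infty$, since $\sG^{\delta_0}$ is invariant. Hence every $\sF^\zeta$ is $Q_e$-invariant.

\textbf{Step 2: An inclusion.} Let $\varphi(\zeta)$ be the supremum of $k-t-t'$ over all $X\in\sF_t^\zeta$ and $X'\in\sF_{t'}^{\bar\zeta}$ with $\Hom^\bullet(\bD X'\an k,X)\ne0$. It is single-valued because $\bD\,\overline{b}\cong b\,\bD$. We may take $X$ and $X'$ in the subcategories $\cP_i$, so $\varphi$ is locally a maximum of harmonic functions. Since $\varpi^*\sG^{w_0\delta_0}=\sG^{-\delta_0}$, the bound \eqref{pairing} gives $\varphi\leqslant-c$.

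Now take $\zeta$ real and close to $0$, so that $\bar\zeta=\zeta$. By \eqref{positive} and Step 1,
\begin{equation}\label{inclusion}
\sF^\zeta_{t+c/2}\subset\sK_t.
\end{equation}

\textbf{Step 3: Equality.} Let $n=|Y_e|$. The $[L_y]$ form a basis of $K_0(\cD)$ over $\bZ[v^{\pm1}]$, where $v=\an1$. Put
$$\psi(\zeta)=\min\Big\{\sum_{j=1}^n t_j-\deg_v\det([X_1],\dots,[X_n]):\ X_j\in\sF^\zeta_{t_j}\Big\}.$$
By multilinearity we may take the $X_j$ in the $\cP_i$, so $\psi$ is locally a minimum of harmonic functions. The sum $\psi(\zeta)+\psi(\bar\zeta)$ is single-valued, because $\det b\cdot\det\overline b=1$.

To compute it, use the bilinear form $\sum_kv^k\chi(\bD X'\an k,X)$. In the basis $[L_y]$ its determinant has degree $0$. On the two limit filtrations it has degree at most $t+t'-c$, and its leading form is nondegenerate, by \eqref{pairing} and the remark after it. Taking Gram determinants gives $\psi(\zeta)+\psi(\bar\zeta)=nc$.

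Thus $\psi=nc/2$ at our real point. In view of \eqref{inclusion}, this says that the classes of objects of $\sF^\zeta_{k+c/2}$ span $K_0(\sK_k/\sK_{k-1})_{\mathbb Q}$. This quotient is semisimple, so $\sF^\zeta_{k+c/2}$ and $\sK_{k-1}$ generate $\sK_k$. Iterating and using commensurability, we obtain $\sF^\zeta_{k+c/2}=\sK_k$ for all $k\in\bZ$.

\textbf{Step 4: Transport.} Follow a generic path from near this real point to near $iR$, with $R$ large. We consider graded pieces up to idempotent completion. At the start, $\sF^\zeta$ refines $\sK$. So its graded pieces are semisimple, and their simple objects modulo $\an1$ form the set $Y_e$.

When some of the $t_i$ meet, their order is reversed. By (1), the image of each $\cP_i$ in the common graded piece maps by an equivalence onto the $i$-th graded piece on either side. This image is the intersection of steps from the two sides, so it is $Q_e$-stable. Hence the graded pieces stay semisimple, and the equivalences are equivariant. They identify the sets of simple objects and their central extensions. (An abstract isomorphism of extensions suffices: an algebraic central extension by $\bC^\times$ is trivial exactly when $\bC^\times$ meets the commutator subgroup trivially.)

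At the end, $\sF^\zeta$ refines $\sG^{\delta_0}$. So $D^b(Z_w)$ has a finite invariant chain of thick subcategories with semisimple quotients. The first one is generated by orthogonal exceptional objects and is therefore admissible. We pass to its orthogonal and continue.
\end{proof}

\section{Periodic exceptional collections}
Choose a regular dominant cocharacter $\sigma$ such that the numbers $\sigma_w=\an{w\lambda,\sigma}$ are distinct and $h_w>h_{w'}$ implies $\sigma_w>\sigma_{w'}$. Adding a large multiple of $h$ to a generic cocharacter achieves this. Let a second copy of $\bC^\times$ act on $\Nt$ through $\sigma$, with twists denoted $\{m\}$. Let $\cC$ be the bounded derived category of $(\bC^\times)^2$-equivariant coherent sheaves on $\Nt$ supported over $\fn$.

Call a category with twists \emph{bounded} if each $\Hom^\bullet(X\{m\},X')$ is finite-dimensional and vanishes for $m\gg0$. The category $\cC$ is bounded, because its nonequivariant Hom spaces are finite $\bC[\fg]$-modules supported on $\fn$.

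For $\tau$ in the upper half-plane, put $z=h+\tau\sigma$ and $\Lambda=\bZ+\bZ\tau$. Write a complex number as $u=t(u)+m(u)\tau$ with $t(u),m(u)$ real. The element $k+m\tau\in\Lambda$ acts on $\cC$ by $\an k\{m\}$. In particular, a character $\chi$ of $T$ acts as $\chi(z)$. The sets $t=\mathrm{const}$ are called \emph{lines}.

\subsection{Markings and their transport}
We will use the bar construction in the following form. In the quotient by an exceptional collection $(A_i)$, the complex $\Hom^\bullet(X,X')$ is filtered by shifts of
\begin{equation}\label{chain}
\Hom^\bullet(X,A_{i_1})\otimes\Hom^\bullet(A_{i_1},A_{i_2})\otimes\dots\otimes\Hom^\bullet(A_{i_k},X'),\qquad i_1<\dots<i_k,\ k\geqslant0.
\end{equation}

\begin{defin}
A \emph{configuration} is a union $U\subset\bC$ of $|W|$ distinct cosets of $\Lambda$. A \emph{marking} of $U$ consists of the following $\Lambda$-equivariant data.
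\begin{enumerate}
\item A filtration $F$ of $\cC$ with jumps at $t(U)$, such that each $\cC/F_t$ is bounded.
\item Objects $E_u\in F_{t(u)}/F_{<t(u)}$, $u\in U$, given up to isomorphism and shift. On each line they form a full exceptional collection, ordered by $m(u)$.
\end{enumerate}
\end{defin}

An \emph{ordering} of a strip $U_{a,b}=\{u\in U:a<t(u)\leqslant b\}$ is an injective real function $o$ with $o(u+\tau)=o(u)+1$ that increases with $m$ on each line.

\begin{lem}\label{lift}
Given a marking and an ordering, there are unique lifts $\tilde E_u\in F_{t(u)}/F_a$ that form a full exceptional collection of $F_b/F_a$ ordered by $o$. Conversely, suppose that $\cC/F_a$ is bounded and that $F_a\an1/F_a$ has such a $\tau$-periodic collection indexed by $U_{a,a+1}$. Then its subsets $\{t(u)\leqslant t\}$ define a marking.
\end{lem}
\begin{proof}
We add one line at a time. Take any lift $X$ of $E_u$. By boundedness, finitely many mutations through the objects already lifted give $\Hom^\bullet(\tilde E_{u'},X)=0$ for $o(u')>o(u)$. Finitely many more give $\Hom^\bullet(X,\tilde E_{u'})=0$ for $o(u')<o(u)$, and they preserve the first condition. For two such lifts with $o(u_1)\geqslant o(u_2)$, all terms of \eqref{chain} with $k>0$ vanish. So the morphisms between them are those in the graded piece. This gives exceptionality and uniqueness. The converse, including boundedness, follows from \eqref{chain}.
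\end{proof}

Choose $a\notin t(U)$. An ordering of $U_{a,a+1}$ remains an ordering for all nearby $(\tau,U')$. So Lemma \ref{lift} identifies the markings of $U$ with those of $U'$. This bijection does not depend on $a$ or $o$: it splits each graded piece by subsets of the $E_u$. Thus markings form a covering space of the space of configurations. We call its sections \emph{flat families}. We record two consequences.

\begin{itemize}
\item[(T1)] Let $(E_u)_{u\in U}$ be a $\Lambda$-equivariant full exceptional collection of $\cC$. Call it \emph{adapted} to $U$ if $m(u)<m(u')$ whenever $u,u'$ are distinct points on one line and a chain of nonzero morphisms leads from $E_u$ to $E_{u'}$. By \eqref{chain}, the subsets $\{t(u)\leqslant t\}$ then define a marking, provided that the quotients are bounded. Along a path on which the collection stays adapted, this formula gives the transport of that marking.
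\item[(T2)] Along a path on which no point crosses the edges of a strip, $F_b/F_a$ is constant. Its collection for the ordering $o=m$ changes only when two values of $m$ cross. It then changes by a mutation of the two objects involved.
\end{itemize}

\subsection{Standard objects}
Let $\cO_\fn$ be the structure sheaf of the fiber of $\Nt$ over $\fb_{w_0}$. For $x\in W_a$ and $\delta\in yA_0$, define $T\times\bC^\times$-equivariant objects
$$\Delta_x=b(w_0x)^{-1}\cO_\fn,\qquad \Delta^\delta_x=b(y)\Delta_{xy}.$$
Then $\Delta_{xs}=T_s\Delta_x$ if $xsA_0$ is on the positive side of $xA_0$. For $w\in W$ we also have
\begin{equation}\label{periodic}
\Delta^\delta_{w_0}=\cO_\fn,\qquad\Delta^\delta_{\mathsf t_\mu x}=\Delta_x^\delta\otimes\bC_{-\mu},\qquad\Delta_w^{\delta+\mu}=\Delta_w^\delta(\mu)\otimes\bC_{-w\mu}.
\end{equation}

\begin{exa}
For $G=SL_2$, the object $\Delta_s$ is the structure sheaf of a fiber of $T^*\mathbb P^1$. The object $\Delta_1\an1$ is the structure sheaf of the union of this fiber and the zero section. The cone $R_s\Delta_s$ is a twist of $\cO_{\mathbb P^1}(-1)[1]$.
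\end{exa}

\begin{lem}\label{standard}
Let $w\in W$.
\begin{enumerate}
\item Let $\delta,\delta'$ lie in adjacent alcoves exchanged by a reflection $\varrho$, and let $w'$ be the linear part of $w\varrho$. If $w'<w$, then $\Delta_w^\delta=\Delta_w^{\delta'}$. If $w'>w$, they are isomorphic modulo the objects $\Delta^\delta_{w\varrho}\an{\pm1}$.
\item The object $\Delta_w^\delta$ is supported over the closure of the $\exp(\fn)$-orbit of $\fb_w$. Over the orbit, it is the structure sheaf of the conormal bundle twisted by $\an{l(w)-l(w_0)}$. The twists of the $\Delta_w^\delta$ generate $\cC$.
\item If $\Hom^\bullet_{T\times\bC^\times}(\Delta^\delta_x\an k,\Delta_{x'}^\delta)\ne0$, then $x\delta-x'\delta$ is a nonnegative combination of positive roots. For $x=x'$ there are only scalars, with $k=0$.
\item Let $C_0=l(w_0)+\sum_{\alpha>0}\alpha(h)$. For $w'\in W_Lw$, the weights of the fiber of $\Delta_w^\delta$ at $(0,\fb_{w'})$ are at most $C_0-l(w)$. The bound is attained for $w'=w$.
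\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that we cross from $yA_0$ to $ysA_0$ in the positive direction. The new object is $b(y)T_s\Delta_{wys}$. If $w'<w$, this is $b(y)\Delta_{wy}$. Otherwise it is $b(y)T_s^2\Delta_{wy}$, while $\Delta^\delta_{w\varrho}=b(y)T_s\Delta_{wy}$. By \eqref{triangle}, both $X$ and $T_s^2X$ are isomorphic to $R_sX$ modulo $T_sX\an{\pm1}$.

(2) For $\delta\in A_0$, use \eqref{R} and descending induction on $w$. The other alcoves follow from (1). The conormal bundles are affine spaces that stratify the preimage of $\fn$, which gives generation.

(3) For $g\in W_a$, a braid takes the pair to $(\Delta^{g\delta}_{xg^{-1}},\Delta^{g\delta}_{x'g^{-1}})$. So we may assume $x'=w_0$, and the target is $\cO_\fn$. The $T$-weights of $\operatorname{Ext}^\bullet(\cO_\fn,\cO_\fn)$ are sums of negative roots, and the part of weight zero is $\bC$. This settles the case where the linear part $w$ of $x$ is $w_0$.

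Otherwise, move a generic $\delta$ in the direction $-\lambda$. The vector $x\delta-w_0\delta$ decreases at the rate $w\lambda-w_0\lambda$. At a wall, (1) lets us keep a nonzero Hom by replacing $x$ with $x$ or $x\varrho$, and this does not change the vector. By boundedness and \eqref{periodic}, its pairing with $\sigma$ is bounded below. So we reach $w=w_0$. The vector is then nonnegative, and hence it was so at the start.

(4) The equality follows from (2) and the Koszul resolution. For the bound, (1) reduces us to $\delta\in A_0$, where we use descending induction. Let $s=s_\alpha$ with $ws>w$, and put $X=\Delta_{ws}$ and $a=\an{w'\alpha,h}\geqslant0$. Consider the projective line through $\fb_{w'}$ and $\fb_{w's}$.

If $a=0$, the line is fixed pointwise, and the weights of $X$ on it are bounded by those at its two ends. Then \eqref{triangle} and \eqref{R} raise the bound by at most $1$. If $a>0$, the support of $X$ meets the line only at $\fb_{w's}$. Taking sections on the line lowers the top weight by $a$, and the line bundles in \eqref{R} cancel. The divisor adds $a+2$, and the twist in \eqref{triangle} subtracts $1$. Again the bound rises by $1$.
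\end{proof}
By (2) and (3), the objects $\Delta^\delta_w\an k\{m\}$ form a full exceptional collection of $\cC$, ordered by $m-\an{w\delta,\sigma}$. Quotients by its periodic subsets are bounded, by \eqref{chain}.

\subsection{The limit marking}
Consider a configuration generated by points $u_w=-\an{w\delta(\zeta),z}+\varepsilon_w$. For a pair $w,w'$, write $D\sigma=\sigma_w-\sigma_{w'}$, and similarly $Dh$, $D\varepsilon$ and $Du$. Fix a real number $N$. For all pairs with $D\sigma>0$, and hence $Dh\geqslant0$, we impose
\begin{align}
m(\zeta)|\tau|^2D\sigma+N\,Dh+t(D\varepsilon)&>1&&\text{if $w^{-1}w'$ is a reflection},\label{A}\\
m(\zeta)(Dh+2\re\tau\,D\sigma)-m(D\varepsilon)&>N\,D\sigma&&\text{if $t(Du)\in\bZ$}.\label{B}
\end{align}

\begin{lem}\label{limit}
Assume \eqref{A} and \eqref{B}. When the $t(u_w)$ are distinct modulo $\bZ$, place $\Delta_w^{\delta(r)}$ at $u_w$, for a real $r>t(\zeta)+N$. The resulting marking does not depend on $r$. These markings extend to a flat family, which we call the \emph{limit marking}.
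\end{lem}
\begin{proof}
Let $\delta(r)$ lie on the wall of $\varrho$, with $w'>w$ as in Lemma \ref{standard}(1). The object $\Delta_{w\varrho}$ is placed at the point $u'$ with $u_w-u'=(r-\zeta)(Dh+\tau D\sigma)+D\varepsilon$. By \eqref{A},
$$t(u_w)-t(u')=(r-t(\zeta))Dh+m(\zeta)|\tau|^2D\sigma+t(D\varepsilon)>1.$$
So crossing the wall changes the object at $u_w$ only modulo $F_{<t(u_w)}$.

For flatness, it suffices to consider a configuration at which just the lines of one pair $w,w'$ meet. We have
$$m(u_{w'})-m(u_w)=\an{w\delta(r)-w'\delta(r),\sigma}$$
when $(r-t(\zeta))D\sigma$ is the left side of \eqref{B}. This $r$ exceeds $t(\zeta)+N$. By Lemma \ref{standard}(3), the collection $\Delta^{\delta(r)}$ is adapted near the configuration. It gives the limit marking on both sides, and (T1) applies.
\end{proof}

\section{A spectral curve}
\subsection{The configuration}
Let $(e_w)$ be the basis of $\bC[W]$. For a weight $\mu$, put
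$$\mathbf A_\mu e_w=-\an{w\mu,z}e_w+\sum_{\alpha>0}\an{\mu,\alpha^\vee}\big(i\cot\pi\an{\delta,\alpha^\vee}+\operatorname{sgn}(w\alpha)\big)e_{ws_\alpha}.$$
The operators $\nabla^z_\mu=\frac{\epsilon}{2\pi i}\partial_\mu+\mathbf A_\mu$ form the trigonometric Knizhnik--Zamolodchikov connection of a principal series module, and the $\mathbf A_\mu$ commute \cite[Chapter 1]{Ch}.

We recall its intertwiners. Let $\mathbf s_j$ be left multiplication by a simple reflection $s_j$. For the highest root $\vartheta$, put $\alpha_0(z)=\epsilon-\vartheta(z)$ and $\mathbf s_0e_w=e^{-2\pi i\an{w\delta,\vartheta^\vee}}e_{s_\vartheta w}$. The operators
$$\frac{\alpha_j(z)\mathbf s_j+2}{\alpha_j(z)+2}$$
intertwine $\nabla^z$ with $\nabla^{s_jz}$ and satisfy the Coxeter relations. Their product along the translation $z\mapsto z-\epsilon\nu$ gives, at $\epsilon=0$, an operator $M_\nu$ that commutes with the $\mathbf A_\mu$. It is multiplicative in the cocharacter $\nu$.

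Put $\delta=\delta(\zeta)$. Let $p$ be an eigenvalue of $\mathbf A_\lambda$ and $\omega$ the corresponding eigenvalue of $M_\sigma$. Both are algebraic in $\tau$ and $e^{2\pi i\zeta}$. Take the term of order $\epsilon$ in the intertwining relation, and take its trace against the eigenprojector. This gives
\begin{equation}\label{closed}
\partial_\zeta\log\omega=2\pi i\,\partial_\tau p.
\end{equation}

As $\im\zeta\to+\infty$, the matrix $\mathbf A_\lambda$ tends exponentially fast to a triangular one. So there are branches $p_w\to-\an{w\lambda,z}$, and $\omega_w\sim C_we^{-2\pi i\an{w\delta,\sigma}}$ by \eqref{closed}. The leading term of the trace of $M_\sigma$ comes from choosing $\mathbf s_j$ in every factor. Hence $C_1=\prod_{\alpha>0}\big(\alpha(z)/(\alpha(z)+2)\big)^{\alpha(\sigma)}$. By multiplicativity, this holds for any cocharacter in place of $\sigma$. Conjugating by the finite intertwiners, we find
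$$C_w/C_1=\prod_{\alpha\in\Inv(w)}\big(1-4/\alpha(z)^2\big)^{\alpha(\sigma)}.$$
From now on we divide $\omega$ by $C_1$. Using principal branches, define
\begin{gather}
g(a)=\frac{(a+2)\log(a+2)+(a-2)\log(a-2)-2a\log a}{2\pi i},\qquad c_w(\tau)=\sum_{\alpha\in\Inv(w)}g(\alpha(z)),\notag\\
u_w(\tau,\zeta)=-\an{w\delta(\zeta),z}+c_w(\tau)+\int_{i\infty}^\zeta\big(p_w+\an{w\lambda,z}\big)\,d\zeta.\label{u}
\end{gather}
For $x=\mathsf t_\mu w$, put $u_x=u_w-\mu(z)$. By \eqref{closed} and the formula for $C_w/C_1$, every analytic continuation $u$ satisfies
\begin{equation}\label{du}
\partial_\zeta u=p,\qquad e^{2\pi i\,\partial_\tau u}=\omega.
\end{equation}

\begin{lem}\label{periods}
The set $U(\tau,\zeta)=\bigcup_w(u_w+\Lambda)$ is single-valued on $\Omega/\bZ$. In the lower half-plane it is given by \eqref{u} for the line $w_0\delta_0+\zeta'(-w_0\lambda)$, with $\zeta'=-\zeta$.
\end{lem}
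\begin{proof}
Continuation along a loop sends $u_w$ to some $u_{w'}+C(\tau)$. By \eqref{du}, the derivative $C'$ is an integer. Loops persist as $\tau$ varies generically. So it suffices to show that $C(\tau)$ is a fixed element of $\Lambda$ plus $o(1)$ as $\tau\to\infty$.

Let $d_0=\operatorname{dist}(\zeta,\Sigma)$. If $d_0\geqslant M/|\tau|$ with $M$ large, the diagonal of $\mathbf A_\lambda$ dominates, and
$$p_w=-\an{w\lambda,z}+O\big(|\tau|^{-1}(1+d_0^{-2})\big).$$
The error also decays exponentially with $|\im\zeta|$. Since $c_w\to0$, in this region we have
\begin{equation}\label{linear}
u_x=-\an{x\delta,z}+O(1/M)+o(1).
\end{equation}

Now consider a wall, with reflection $\varrho$. The $\mathbf A_\mu$ with $\mu$ parallel to the wall are regular near it. Their spectral projectors split $\bC[W]$ into blocks of rank two, which tend to the coordinate planes of the pairs $\{x,x\varrho\}$. Choose a side of the wall, and label each pair so that $x\varrho\delta-x\delta$ is a positive multiple of a positive root on that side. Put
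$$\eta=\an{x\varrho\delta-x\delta,z},\qquad d=u_x-u_{x\varrho}.$$
For bounded $\eta$, the sum $u_x+u_{x\varrho}$ still satisfies \eqref{linear}, while $\eta^2(\partial_\eta d)^2$ tends uniformly to $\eta^2-4/\pi^2$. Letting $M\to\infty$ in \eqref{linear} fixes the constant of integration, so $d$ tends to
\begin{equation}\label{model}
\sqrt{\eta^2-4/\pi^2}+\frac2\pi\arcsin\frac2{\pi\eta}.
\end{equation}
Thus each block has two branch points, near $\eta=\pm2/\pi$, at which $d=\pm1+o(1)$. A turn around one of them exchanges $u_x$ with $u_{x\varrho}\pm1+o(1)$. A small turn around the wall adds $\pm2$ to each branch. Finally, $u_w(\zeta+1)=u_w(\zeta)-\an{w\lambda,z}$ near $i\infty$. These loops generate all the others, which proves the first claim. In particular, $d=\pm1$ exactly at the branch points.

Right multiplication by $w_0$, together with $(\delta,\mu)\mapsto(w_0\delta,w_0\mu)$, preserves $\mathbf A_\mu$ and $M_\sigma$. So the functions \eqref{u} for the second line also satisfy \eqref{du} and \eqref{linear}. The same argument identifies them with ours.
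\end{proof}

Call $(\tau,\zeta)$ a \emph{collision} if $U(\tau,\zeta)$ has fewer than $|W|$ cosets. Collisions form an analytic hypersurface. A turn around a collision mutates a marking and could change it. We now construct markings for which this never happens.

\subsection{Large $\tau$}
\begin{pro}\label{large}
Let $\arg\tau=\pi/4$ with $|\tau|$ large. Away from collisions there is an equivariant flat family of markings of $U(\tau,\zeta)$. For $\im\zeta\geqslant1$ it is the limit marking. For $\im\zeta\leqslant-1$ it is $T_{w_0}$ applied to the limit marking for the line $w_0\delta_0+\zeta'(-w_0\lambda)$.
\end{pro}
\begin{proof}
\textbf{Step 1: The two half-planes.} For $\im\zeta\geqslant1$ we have $\varepsilon_w=o(1)$ and $m(\zeta)|\tau|^2\geqslant|\tau|$. So \eqref{A} and \eqref{B} hold with $N=-1$, and the limit marking is flat. By \eqref{periodic}, the translation $\zeta\mapsto\zeta+1$ acts on it by $\theta_\lambda$, as required. The lower half-plane is symmetric, since $\overline{b(y)}\Delta_{xy}=T_{w_0}\Delta_{xw_0}^{w_0\delta}$ for $\delta\in yA_0$.

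\textbf{Step 2: Different blocks.} Let $|\im\zeta|\leqslant2$ and $r=t(\zeta)=\re\zeta-\im\zeta$. Then
$$\re u_x=-\re\tau\,\an{x\delta(r),\sigma}-\an{x\delta(r),h}+O(1).$$
Group the elements $x$ into blocks $\{x,x\varrho\}$ for the wall nearest to $r$. Suppose that there is a nonzero morphism $\Delta_x^{\delta(r)}\an k\to\Delta_{x'}^{\delta(r)}$ between different blocks. By Lemma \ref{standard}(3), the number $a=\an{x\delta(r)-x'\delta(r),\sigma}$ is bounded below by a positive constant. Both $k$ and $\an{x\delta(r)-x'\delta(r),h}$ are $O(a)$, by finite generation. So, for large $\tau$, such morphisms increase real parts by more than any fixed amount.

A collection in which morphisms do not decrease real parts is adapted, because $\re\tau>0$. It remains to choose a suitable exceptional pair in each block.

\textbf{Step 3: One block.} After applying a braid, we may assume that the chosen side of the wall is $A_0$ and that $\varrho=s$. Put $\Delta=\Delta_x$, $\Delta'=T_s\Delta$ and $P=R_s\Delta$. There are no morphisms from $\Delta$ to the $\Delta'\an k$. Using \eqref{triangle}, we find that the only other morphisms within the pairs $(\Delta',\Delta)$, $(\Delta,P)$ and $(P,\Delta')$ are
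$$\Delta'\an{\pm1}\to\Delta,\qquad P\an{-2}\to\Delta\to P,\qquad P\an{-2}\to\Delta'\an{-1}\to P,\qquad P\an{-2}\to P,$$
up to shifts and scalars.

Draw the curves $\re d=\pm1$ issuing from the two branch points. In the model \eqref{model}, each branch point emits one curve to $\eta=0$ and two curves to $\pm i\infty$. This picture is stable: the zeros of $(\partial_\eta d)^2$ are simple, and near $\eta=0$ every level curve of $\re d$ runs into $0$. The curves cut out a right region, a left region, and an upper and a lower strip on which $|\re d|<1$. Continue $u_x$ and $u_{xs}$ from the right region across the unbounded curves, and place objects as follows.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & at $u_x$ & at $u_{xs}+1$\\\hline
right region & $\Delta$ & $\Delta'\an1$\\\hline
upper strip & $\Delta$ & $P$\\\hline
lower strip & $P$ & $\Delta'\an1$\\\hline
\end{tabular}
\end{center}
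By the list above, morphisms do not decrease real parts on the closure of each region.

On the three curves $\re d=1$, one of the two points is vertically above the other, so it has smaller $t$. On the upper curve the higher point carries $\Delta$, and on the lower curve it carries $\Delta'\an1$. On the curve to $0$, across which the two labels are exchanged, it carries $P$. In each case the other object changes by the triangle $\Delta'\an1\to\Delta\to P$, so it changes only modulo the higher one. Hence the markings agree on the curves, and (T1) gives a flat family.

Apply the same construction from the left, to the objects $b\Delta$, $b\Delta'$ and $bP$ for a braid $b$. It places $b\Delta'$ at $u_x$ and $bP$ at $u_{xs}$ in the upper strip. It places $b\Delta$ at $u_{xs}$ and $bP$ at $u_x+1$ in the lower strip. By \eqref{triangle}, this matches the table for $b=T_s^{-1}$ in the upper strip and for $b=T_s$ in the lower strip. This holds in all blocks at once. So a counterclockwise half-turn acts by $T_s^{-1}$ and a clockwise one by $T_s$, which is equivariance.

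Finally, for $1\leqslant\im\zeta\leqslant2$ and away from the strips, our collection is $\Delta^{\delta(r)}$ with $r=t(\zeta)$. It gives the limit marking. The same holds below the real axis, so the families glue.
\end{proof}

\subsection{Moving $\tau$}
\begin{lem}\label{isotopy}
There is a countable subset of the upper half-plane with the following property. Along a smooth path of $\tau$ that avoids it, every equivariant flat family of markings extends to an equivariant flat family in $(\tau,\zeta)$.
\end{lem}
\begin{proof}
We show that the complement of the collisions in $\Omega/\bZ$ is a trivial fibration over the path. After excluding countably many $\tau$, the collisions form a locally finite set of disjoint smooth sections.

Near a puncture, a difference of two branches has the form $a(\tau)\log q+f(\tau,q)$. Here $q$ is a root of a local coordinate and $f$ is holomorphic, again outside countably many $\tau$. The coefficient $a$ is either zero or nowhere zero. If it is zero, the collisions of the two branches stay away from the puncture, outside countably many $\tau$. Otherwise a collision solves $a(\tau)\log q+f=k+m\tau$ with $|k|+|m|=O(|\log q|)$. It therefore moves in the coordinate $\log q$ with speed $O(|\log q|)$.

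By a partition of unity, there is a time-dependent vector field with the same bound that is tangent to all the collisions. By Gronwall's inequality its flow is complete. This flow is the required trivialization. It preserves the homotopy classes of loops in $\Omega/\bZ$, and hence the braids $b(\gamma)$.
\end{proof}

\section{The limit $\tau\to0$}
Define $j:\cC\to\cD$ by forgetting the action of $\sigma$ and putting $jX=X|_{\St}\otimes_{\bC[S]}\bC_e$. This functor commutes with $B_a$. Its image generates $\cD$, since the objects $\cO_{\St}(\mu)\an k\otimes_{\bC[S]}\bC_e$ are summands of objects in the image.

\begin{lem}\label{restriction}
Let $\mathcal N\subset\mathcal X,\mathcal X'$ be thick subcategories of $\cC$ that are stable under $\{\pm1\}$ and $\an{-1}$. If $\Hom^\bullet(\mathcal X,\mathcal X')=0$ modulo $\mathcal N$, then the same holds for the subcategories generated by their images under $j$.
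\end{lem}
\begin{proof}
We factor $j$ into functors $\phi$ with an adjoint $\phi'$ such that $\phi'\phi X$ is built from twists $X\an{-k}\{m\}$ with $k\geqslant0$. Such an adjunction descends to the quotients by $\mathcal N$ and its image, and so preserves the vanishing.

First we forget $\sigma$. After adjoining direct sums, which does not change morphisms between compact objects in the quotients, we have $\phi'\phi X=\bigoplus_mX\{m\}$. Next we restrict perfect complexes to the derived fiber over $e$, using one homogeneous equation at a time. For an equation of weight $k$, the right adjoint produces $X$ and $X\an k$, while the left adjoint produces $X$ and $X\an{-k}$. One of the two has the required sign. Finally we push forward to $\St$, again one equation at a time, and the same choice is available.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
\textbf{Step 1: The path.} Take $\tau_1$ as in Proposition \ref{large}, and a path from $\tau_1$ towards $0$ that avoids the countable set of Lemma \ref{isotopy}. We keep $\pi/6\leqslant\arg\tau\leqslant\pi/3$ until $|\tau|$ is small. Afterwards we keep $|\tau|$ small and $\pi/6\leqslant\arg\tau<\pi/2$. The path ends along $\tau=iy+ky^2$, $y\to0$, for some $k>0$. We obtain an equivariant flat family $F(\tau,\zeta)$ over the path.

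We follow it along $\zeta\in\bR_{>0}\tau$, where $t(\zeta)=0$. Put $R=\im\zeta$. Perturbation of eigenvalues gives $p_w+\an{w\lambda,z}=O(e^{-R/C})$, uniformly on the path. So $\varepsilon_w=c_w(\tau)+O(e^{-R/C})$ is bounded. Choose $N$ so that \eqref{A} holds whenever $Dh>0$. On a compact part of the path, \eqref{A} and \eqref{B} hold for all large $R$.

Now let $|\tau|$ be small and $R\geqslant|\tau|^{-1/2}$. If $Dh>0$, the left side of \eqref{B} is at least $(R\,Dh-O(1))/\im\tau$, so \eqref{B} holds. If $Dh=0$, then $w'\in W_Lw$. Since $g(0)=-1$, we have
$$D\varepsilon=l(w')-l(w)+O(|\tau|\log|\tau|^{-1}).$$
The term $m(\zeta)|\tau|^2\geqslant|\tau|^{1/2}$ dominates the error, so \eqref{A} holds. For $\arg\tau\leqslant\pi/3$, the left side of \eqref{B} is at least $R\,D\sigma-O(\log|\tau|^{-1})$, so \eqref{B} holds. For larger arguments we take $R=|\tau|^{-1/2}$. Then $t(Du)$ is an integer plus a small positive number, and \eqref{B} is vacuous.

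By Lemma \ref{limit}, $F$ is therefore the limit marking at $R=|\tau|^{-1/2}$ for all small $\tau$. There the numbers $t(u_w)$ tend to
\begin{equation}\label{t0}
t_w^0=-\an{w\delta_0,h}+\re c_w(0)=-\an{w\delta_0,h}-l(w)+\sum_{\alpha\in\Inv(w)}\min(1,\alpha(h)/2).
\end{equation}
Now lower $\zeta$ along its ray to a fixed height $R$. By \eqref{u}, the $t(u_w)$ move by $O(|\tau|^{1/2})+O(e^{-R/C})$. We conclude the following. If $t\notin\bigcup_w(t_w^0+\bZ)$, $R$ is large and $\tau$ is small, then near $\zeta=iR$
\begin{equation}\label{cusp}
F_t\text{ is generated by the }\Delta_w^{\delta(r)}\an k\{m\}\text{ with }t_w^0+k\leqslant t,\quad\text{for every }r>N.
\end{equation}
The same holds near $-iR$, with the line through $w_0\delta_0$ and after applying $T_{w_0}$.

\textbf{Step 2: The limit family.} By \eqref{u}, the branches $u(\tau,\zeta)$ have limits $u^0(\zeta)$ as $\tau\to0$. Since $\omega$ is algebraic, \eqref{du} gives
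\begin{equation}\label{rate}
\partial_\tau u=O(\log y^{-1}),\qquad u=u^0+O(y\log y^{-1}),
\end{equation}
locally uniformly away from a finite subset of $\Omega/\bZ$. The functions $e^{2\pi iu^0}$ have finitely many branches and moderate growth, so they are algebraic in $e^{2\pi i\zeta}$. If two limit branches differ by a constant, the constant is an integer, as one sees at $i\infty$.

Let $u_i^0$ run over the distinct limit branches and their integer translates, and put $t_i=\re u_i^0$. These are distinct harmonic functions. The locus where two of them agree is semialgebraic, so it lies in a finite graph with simply connected complementary regions. The $t_i$ are bounded on each region, because $du^0_i$ has imaginary residues at the punctures.

If $t$ is not one of the $t_i(\zeta)$, then no point crosses the line $t$ near $(0,\zeta)$. So $F_t(\tau,\cdot)$ is constant there. This defines an equivariant family of filtrations $F^\zeta$ of $\cC$.

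\textbf{Step 3: Semiorthogonality.} Consider an edge of the graph on which exactly the functions $t_1,\dots,t_n$ take a common value. The filtrations on its two sides are constant up to reindexing, so we may work near a generic point $\zeta_0$ of the edge. There the $u_i^0$ have distinct values and distinct derivatives. Let $\mathcal T=F_b/F_a$ for a narrow strip around the common value. The points of this strip form $n$ clusters $u_i^0+O(y\log y^{-1})+\bZ\tau$.

We have $m(u)=\im u/y$. Move $\zeta_0$ along the edge by $O(y)$ so that the values of $m$ in different clusters stay a fixed distance apart. Then cross the edge along a perpendicular segment of length $y^{2/3}$. The differences $\im(u_i^0-u_j^0)$ change by $O(y^{4/3})$. With \eqref{rate}, this shows that values of $m$ from different clusters do not cross. By (T2), the subcategory $\cP_i\subset\mathcal T$ generated by the $i$-th cluster is constant on the segment.

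At the two ends the clusters are separated by lines, in opposite orders. So the $\cP_i$ generate the steps of $F^\zeta$ on both sides. Each $\cP_i$ is an intersection of two such steps, and hence does not depend on $y$.

Fix $X\in\cP_i$. We claim that $X$ is generated by objects $\tilde E_u$ with
\begin{equation}\label{spread}
m(u)=\im u_i^0/y+O(\log^2y).
\end{equation}
This can be tested in the $i$-th graded piece on one side of the edge, where the objects of the cluster remain an exceptional collection. By (T2), the extreme values of $m$ needed to generate $X$ vary continuously, and at each moment they move with one of the points. We let $y$ decrease with $\zeta$ fixed inside the region, and then move $\zeta$ to the end of the segment. By \eqref{rate}, the total variation of $m(u)-\im u_i^0/y$ is $O(\log^2y)$. This proves the claim.

Suppose that $\im u_i^0(\zeta_0)>\im u_j^0(\zeta_0)$. For $X\in\cP_i$ and $X'\in\cP_j$, take $y$ small in \eqref{spread}. All objects generating $X$ then come after all objects generating $X'$. Hence $\Hom^\bullet_{\mathcal T}(X,X')=0$.

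By Lemma \ref{restriction}, the filtrations generated by $jF^\zeta$ satisfy (1) and (2) of Definition \ref{harmonic}.

\textbf{Step 4: The two limits.} It remains to identify the filtration $\sF'$ generated by the image of \eqref{cusp}. At $(0,\fb_w)$, the cotangent weights of $\Nt$ are $\alpha(h)$ and $2-\alpha(h)$ for $\alpha\in\Inv(w)$. For the other positive roots they are $-\alpha(h)$ and $2+\alpha(h)$. The normal bundle of $\St$ is constant, so
$$\kappa_w=\mathrm{const}-\sum_{\alpha\in\Inv(w)}\min(2,\alpha(h)).$$
Comparing with \eqref{t0}, we get $t_w^0+n_w(\delta_0)=C_1-l(w)$, where $C_1$ does not depend on $w$ or on the line.

The cocharacter $\sigma$ contracts each point of $Z_{w'}$ to some $(0,\fb_{w''})$ with $w''\in W_Lw'$. So the weights on $Z_{w'}$ are bounded by the weights at these points. By Lemma \ref{standard}(4), the object $j\Delta_w^{\delta(r)}$ has weights at most $C_2-l(w)$ on $Z_w$, for a constant $C_2$. On any other $Z_{w'}$ in its support we have $h_{w'}<h_w$. There its weights tend to $-\infty$ with $r$, by \eqref{periodic}. After shifting the index of our whole family by $C_2-C_1$, we obtain $\sF'_t\subset\sG_t^{\delta_0}$.

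At a jump, consider the thick subcategory of $D^b(Z_w)$ generated by the image of $\sF'_t$. Replacing $r$ by $r+1$ shows that it is invariant under the ample line bundle $\cO(\lambda)$. For $w$ of minimal length in its coset, Lemma \ref{standard}(2) shows that the top piece of $\Delta_w^{\delta(r)}$ is nonzero on an open subset of the fixed component of $\Nt$ containing $Z_w$. So its support contains $Z_w$. By \cite{Th}, the subcategory is all of $D^b(Z_w)$.

Thus $\sF'_t$ and $\sG^{\delta_0}_{<t}$ generate $\sG_t^{\delta_0}$. Since $j\cC$ generates $\cD$, each $L_y$ lies in some $\sF'_t$, and so $\sG^{\delta_0}_{t-C}\subset\sF'_t$ for some $C$. Hence $\sF'=\sG^{\delta_0}$. The same argument, with the same shift, gives $T_{w_0}\sG^{w_0\delta_0}$ at $-i\infty$. This is property (3).
\end{proof}

\end{document}
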